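\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Property}[theorem]{Property}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem*{Question}{Question}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{Example}[theorem]{Example}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\wgd}{w.gl.dim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vN}{\mathcal{N}}

\begin{document}

\title[On the flatness of group von Neumann algebras]{On a Conjecture of L\"uck on the flatness of group von Neumann algebras}
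\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20J05, 16E10, 46L10; Secondary 16S34, 43A07}
\keywords{Group von Neumann algebra, flat dimension, weak global dimension, amenable groups}

\begin{abstract}
We prove L\"uck's conjecture that the von Neumann algebra of a group $G$ is flat over $\C G$ exactly when $G$ is locally virtually cyclic. The same criterion holds for $C^*_r(G)$, $c_0(G)$ and $\ell^p(G)$ with $1\le p<\infty$. We also give a purely algebraic formula for the flat dimension of the von Neumann algebra of any countable amenable group.
\end{abstract}

\maketitle

\section{Introduction}

Murray and von Neumann associated an operator algebra to every discrete group $G$. The group algebra $\C G$ acts on $\ell^2(G)$ by left convolution, and their algebra is obtained by completing it.

\begin{Definition}
The group von Neumann algebra $\vN(G)$ is the closure of $\C G$ in the weak operator topology. The reduced $C^*$-algebra $C^*_r(G)$ is its closure in the operator norm.
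\end{Definition}

In L\"uck's approach \cite{L}, the $L^2$-homology of a $G$-space is computed by tensoring its chain complex with $\vN(G)$. It is therefore important to know how far the functor $\vN(G)\otimes_{\C G}-$ is from being exact. Call a group locally virtually cyclic if each of its finitely generated subgroups has a cyclic subgroup of finite index. L\"uck proposed the following answer.

\begin{Conjecture}[L\"uck, {\cite[Conjecture 6.49]{L}}]
The algebra $\vN(G)$ is flat over $\C G$ if and only if $G$ is locally virtually cyclic.
\end{Conjecture}

The ``if'' part is known and easy. For the converse, either $(i)$ $G$ is not amenable or $(ii)$ $G$ is amenable. In case $(i)$, Kropholler and Lorensen \cite{KL} used a construction of Bartholdi \cite{B} to show that some $\Tor_1^{\C G}(\vN(G),M)$ has positive von Neumann dimension. In case $(ii)$ dimension detects nothing, since all the higher $\Tor$ modules have dimension zero \cite[Theorem 6.37]{L}. Here the earlier results known to us concern particular classes of groups. The lamplighter group is covered by the work of Linnell, L\"uck and Schick \cite{LLS}. Mattox \cite{M} proved the conjecture for a class of elementary amenable groups which includes the torsion-free ones, and he also considered $\ell^p$-spaces and group $C^*$-algebras. We prove the conjecture for all groups, as the lowest case of a result on flat dimension. Below, $\hd G$ is the homological dimension of $G$ over $\C$, and $(\C G)^{\N}$ is the direct product of countably many copies of $\C G$.

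\begin{MainTheorem}
Let $G$ be a group and let $E$ be one of the $\C G$-modules $\vN(G)$, $C^*_r(G)$, $c_0(G)$ or $\ell^p(G)$ with $1\le p<\infty$.
\begin{itemize}
\item[(i)] $E$ is flat if and only if $G$ is locally virtually cyclic.
\item[(ii)] If $G$ is amenable, then $\hd G-1\le \fd E\le \hd G$.
\item[(iii)] If $G$ is countable and amenable, and $E$ is $\vN(G)$, $C^*_r(G)$ or $\ell^p(G)$ with $p\le 2$, then
\[
\fd E=\max\{\hd G-1,\ \fd\,(\C G)^{\N}\}.
\]
\end{itemize}
\end{MainTheorem}

One of our tools comes from the work of Donadze and Thomas \cite{DT} on the weak global dimension of Gaussian rings, which they completed in \cite{DT2}. Their main tool is that $\Tor_n$ is left exact over a ring of weak global dimension $n$ \cite[Lemma 3.2]{DT}. So its vanishing passes to submodules, and then, by way of annihilators, to direct limits \cite[Lemmas 4.5 and 4.7]{DT}. To control the residue field, they exhibit a flat ideal whose quotient contains copies of that field \cite[Lemmas 4.2 and 4.3]{DT}. We carry out the first step over $\C G$, and the proof of Proposition \ref{residue} resembles the second. The trivial module $\C$ plays the part of the residue field, and the null sequences in $E$, inside the bounded ones, play the part of the flat ideal.

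Section 3 deals with arbitrary representations on Banach spaces. We show there that passing to sequence spaces does not raise the flat dimension, and that a non-amenable group has no non-zero flat Banach module at all.

Section 4 treats amenable groups and contains the formula for the flat dimension.

In Section 5 we deduce the conjecture, and we show that both values allowed by part $(ii)$ occur in every positive homological dimension.

In what follows $G$ is a discrete group and $R=\C G$. Unadorned $\otimes$, $\Tor$ and $\fd$ are taken over $R$. In $\Tor_i(X,M)$, the module $X$ is a right module and $M$ is a left module. The choice of side is immaterial because of the involution of $R$. Functions on $G$ form a right module by $(fg)(x)=f(xg^{-1})$, and $c_0(G)$ consists of the functions vanishing at infinity. The map $a\mapsto a\delta_1$ identifies $C^*_r(G)$ and $\vN(G)$ with submodules of $\ell^2(G)$ containing $\ell^1(G)$.

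\section{Preliminary Results}

We collect here the facts about groups and about $\Tor$ on which the proofs depend.

\begin{Definition}
The flat dimension $\fd X$ is the least $d\ge 0$ with $\Tor_{d+1}(X,-)=0$, or $\infty$ if there is none. The weak global dimension $\wgd R$ is the supremum of the flat dimensions of all modules. We write $\hd G$ and $\cd G$ for the flat and the projective dimension of the trivial module $\C$.
\end{Definition}

It is enough to test the vanishing of $\Tor_{d+1}(X,-)$ on cyclic modules. The next lemma is standard.

\begin{lemma}\label{basic}
Let $X$ be a right $R$-module and $M$ a left $R$-module.
\begin{itemize}
\item[(i)] $\Tor_i(X,M)\cong H_i(G,X\otimes_{\C}M)$. Moreover $\wgd R=\hd G$, and the global dimension of $R$ is $\cd G$.
\item[(ii)] $\fd X$ is the supremum of $\fd_{\C H}X$ over the finitely generated subgroups $H$ of $G$.
\item[(iii)] If $H$ has finite index in $G$, then $\fd X=\fd_{\C H}X$.
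\end{itemize}
\end{lemma}
\begin{proof}
Tensoring a projective resolution of $\C$ with $M$ over $\C$ gives a projective resolution of $M$, and $(i)$ follows (see \cite[Chapter III]{Br}). Since $R$ is free over $\C H$, we have $\fd_{\C H}X\le\fd X$ for every subgroup $H$. The opposite inequalities follow from $(i)$. In $(ii)$ we use that group homology commutes with directed unions. In $(iii)$ we use that, by transfer, $H_i(G,-)$ is a direct summand of $H_i(H,-)$ on $R$-modules.
\end{proof}

By a probability we mean an element of $R$ whose coefficients are non-negative and add up to $1$. It is symmetric if it is fixed by the involution $g\mapsto g^{-1}$. We use the classical criteria of F{\o}lner, Reiter and Kesten (see \cite{P}).

\begin{theorem}\label{amenable}
Each of the following conditions is equivalent to the amenability of $G$.
\begin{itemize}
\item[(i)] There is a left invariant mean on the bounded functions on $G$.
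\item[(ii)] For every finite $S\subset G$ and $\varepsilon>0$, some non-empty finite $F\subset G$ satisfies $|FS|\le(1+\varepsilon)|F|$.
\item[(iii)] For every finite $S\subset G$ and $\varepsilon>0$, some probability $\mu$ satisfies $\|\mu s-\mu\|_1<\varepsilon$ for all $s\in S$.
\item[(iv)] Every symmetric probability $\nu$ satisfies $\limsup_k \nu^k(1)^{1/k}=1$.
\end{itemize}
Subgroups of amenable groups are amenable, and non-abelian free groups are not.
\end{theorem}

\begin{theorem}[Dunwoody, \cite{Du}]\label{dunwoody}
A finitely generated group $G$ with $\cd G\le 1$ has a free subgroup of finite index.
\end{theorem}

The following theorem is needed only for the examples in Section 5.

\begin{theorem}[Stammbach, \cite{S}]\label{stammbach}
If $G$ is solvable, then $\hd G$ equals the Hirsch length of $G$.
\end{theorem}

We end this section with the principle taken from \cite[Lemma 3.2]{DT}.

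\begin{lemma}\label{top}
Suppose that $\wgd R\le d+1$, where $d\ge0$. Then the class of modules of flat dimension at most $d$ is closed under submodules and under direct limits.
\end{lemma}
\begin{proof}
If $X\subset Y$, then $\Tor_{d+2}(Y/X,M)=0$. Hence $\Tor_{d+1}(X,M)$ embeds in $\Tor_{d+1}(Y,M)$. The second assertion holds because $\Tor$ commutes with direct limits.
\end{proof}

\section{Some results on Banach modules}

A \emph{Banach module} is a complex Banach space $E$ with a right action of $G$ by bounded linear operators. Inside the module $E^{\N}$ of all sequences in $E$, let $E_b$ be the submodule of bounded sequences and $E_0$ the submodule of sequences tending to $0$.

The first lemma turns the vanishing of $\Tor$ into an estimate. The open mapping theorem is used in a similar way by Matsumoto and Morita \cite{MM}. Since $R$ need not be coherent, we combine it with a direct limit.

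\begin{lemma}\label{sequences}
Let $G$ be countable and let $E$ be a Banach module with $\fd E\le d$. Then $E^{\N}$, $E_b$ and $E_0$ have flat dimension at most $d$.
\end{lemma}
\begin{proof}
Let $X$ be one of these three modules, let $M$ be a cyclic left module, and put $i=d+1$. We must show that $\Tor_i(X,M)=0$.

Since $R$ has countable dimension over $\C$, the module $M$ has a free resolution $(F,\partial)$ with a countable basis in each degree. The boundary of a basis element involves only finitely many basis elements. So $F$ is the union of a chain of subcomplexes $F^1\subset F^2\subset\cdots$, each spanned by finitely many basis elements. Each $E\otimes F^k_j$ is a finite power of $E$. We norm it by the sum of the norms of the coordinates. Then it is a Banach space, the differentials are bounded, and the inclusions are isometric.

Fix $k$, and let $Z$ be the closed subspace of cycles in $E\otimes F_i^k$. For $l\ge k$, the space
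\[
Y_l=\{y\in E\otimes F^l_{i+1}\mid \partial y\in Z\}
\]
is also a Banach space. As $\Tor_i(E,M)=0$, we have $Z=\bigcup_l\partial Y_l$. By Baire's theorem, some $\partial Y_l$ is not meagre in $Z$. The open mapping theorem then shows that $\partial:Y_l\to Z$ is surjective and open. Thus there are $l$ and $C$ such that
\begin{equation}\label{fill}
\text{every } z\in Z \text{ equals } \partial y \text{ for some } y\in E\otimes F_{i+1}^l \text{ with } \|y\|\le C\|z\|.
\end{equation}

Now take a cycle in $X\otimes F_i$. It lies in $X\otimes F_i^k$ for some $k$. So it is a sequence $(z_j)$ in the corresponding space $Z$, which is bounded if $X=E_b$ and null if $X=E_0$. Apply (\ref{fill}) to each term. The resulting sequence $(y_j)$ is again bounded or null in the respective cases. It is therefore an element of $X\otimes F^l_{i+1}$, and its boundary is $(z_j)$.
\end{proof}

We turn to non-amenable groups. The next lemma, and the counting argument in the proposition after it, are a variant of Bartholdi's construction \cite{B}. What we add is that his matrix can be chosen to have a block which is invertible on a given Banach module.

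\begin{lemma}\label{subsets}
Let $S$ be a non-empty finite set and $L=\lceil\log_2|S|\rceil+1$. There are $n\ge1$ and non-empty subsets $T_1,\dots,T_n$ of $S$, not necessarily distinct, such that
\[
\bigl|\{y\mid T_y\cap I=\{s\}\}\bigr|\ \ge\ \frac{n}{8L|I|}\qquad\text{whenever } s\in I\subset S .
\]
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of maps $S\to\{1,\dots,2^L\}$. For $1\le k\le L$ and $\omega\in\Omega$, put $T_{k,\omega}=\{s\mid\omega(s)\le 2^{L-k}\}$. Let $T_1,\dots,T_n$ be the non-empty members of this family, counted with multiplicity. Then $1\le n\le L|\Omega|$.

Given $s\in I$, choose $k$ with $2|I|\le 2^k<4|I|$, and note that $1\le k\le L$. The number of $\omega$ with $T_{k,\omega}\cap I=\{s\}$ is
\[
|\Omega|\,2^{-k}(1-2^{-k})^{|I|-1}\ \ge\ \frac{|\Omega|}{4|I|}\Bigl(1-\frac{|I|-1}{2|I|}\Bigr)\ \ge\ \frac{|\Omega|}{8|I|}\ \ge\ \frac n{8L|I|}.\qedhere
\]
\end{proof}

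\begin{prop}\label{nonamenable}
If $G$ is not amenable, then no non-zero Banach module $E$ is flat.
\end{prop}
\begin{proof}
By Theorem \ref{amenable}$(ii)$, there are a finite set $S_0$ and $\lambda>1$ with $|FS_0|\ge\lambda|F|$ for every finite $F\subset G$. For $S=S_0^r$ we get $|FS|\ge\lambda^r|F|$, whereas the number $L$ of Lemma \ref{subsets} is at most $r\log_2|S_0|+2$. Taking $r$ large, we obtain
\begin{equation}\label{expand}
|FS|\ge 16L|F|\qquad\text{for every finite } F\subset G.
\end{equation}
Let $T_1,\dots,T_n\subset S$ be as in Lemma \ref{subsets}, and pick $s_y\in T_y$ for each $y$. For each pair $(s,y)$ with $s\in T_y$ we shall choose a column vector $a_{s,y}\in\C^{2n}$. Let $A$ be the $2n\times n$ matrix over $R$ whose $y$-th column is $\sum_{s\in T_y}a_{s,y}\,s$. Let $A_1$ and $A_2$ be its upper and lower $n\times n$ blocks. We require that
\begin{itemize}
\item[(a)] right multiplication by $A_1$ is invertible on $E^n$;
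\item[(b)] any $2n$ of the vectors $a_{s,y}$ are linearly independent.
\end{itemize}
Condition (a) is open, because the invertible operators on a Banach space form an open set. It holds when $a_{s_y,y}$ is the $y$-th standard basis vector and the other vectors are zero, since then $A_1=\operatorname{diag}(s_1,\dots,s_n)$. Condition (b) is the non-vanishing of finitely many non-zero polynomials, so it holds on a dense set. Hence both can be satisfied.

We claim that the homomorphism of left modules $R^{2n}\to R^n$, $\varphi\mapsto\varphi A$, is injective. Suppose that $\varphi\ne0$ and $\varphi A=0$. Regard $\varphi$ as a function from $G$ to row vectors in $\C^{2n}$, with finite support $F$. For $x\in FS$, put $I_x=\{s\in S\mid xs^{-1}\in F\}$. The element $x$ has exactly $|I_x|$ expressions as $gs$ with $g\in F$ and $s\in S$, so
\[
\sum_{g\in F}\sum_{s\in S}\frac1{|I_{gs}|}=|FS| .
\]
By (\ref{expand}), some $g\in F$ satisfies $\sum_{s}1/|I_{gs}|\ge16L$. By Lemma \ref{subsets}, there are then at least $2n$ pairs $(s,y)$ with $T_y\cap I_{gs}=\{s\}$. For each such pair, the coefficient of $gs$ in the $y$-th entry of $\varphi A$ is
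\[
0=\sum_{t\in T_y}\varphi(gst^{-1})\,a_{t,y}=\varphi(g)\,a_{s,y}.
\]
Now (b) forces $\varphi(g)=0$, which is impossible as $g\in F$. This proves the claim.

After tensoring with $E$, our injection becomes the map $E^n\oplus E^n\to E^n$ given by $(u,w)\mapsto uA_1+wA_2$. By (a), its kernel is isomorphic to $E^n\neq0$. So $E$ is not flat.
\end{proof}

\section{Banach modules over amenable groups}

We now consider Banach modules $E$ with the following property.

\begin{Property}\label{hypo}
The group $G$ acts on $E$ by isometries, and there are $e\in E$ and a bounded linear functional $\tau$ on $E$ such that $\tau(e)=1$ and $\tau(eg)=0$ for all $g\ne1$.
\end{Property}

All the modules in the Main Theorem have this property, with $e=\delta_1$ and $\tau(f)=f(1)$. It is preserved by restriction to a subgroup. For $r\in R$, the coefficient of $g$ in $r$ is $\tau(erg^{-1})$. Hence $r\mapsto er$ embeds $R$ in $E$.

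\begin{lemma}\label{almost}
Let $G$ be amenable and let $E$ satisfy Property \ref{hypo}. For every finite $S\subset G$ and $\varepsilon>0$, there is $v\in E$ with $\|v\|=1$ and $\|vs-v\|<\varepsilon$ for all $s\in S$.
\end{lemma}
\begin{proof}
Let $\mu$ be a probability, and let $\rho\le1$ be the norm of the operator $w\mapsto w\mu$ on $E$. Let $\mu^*$ be the image of $\mu$ under the involution. The symmetric probability $\nu=\mu\mu^*$ acts with norm at most $\rho$. Therefore
\[
\nu^k(1)=\tau(e\nu^k)\le\|\tau\|\,\|e\|\,\rho^k ,
\]
and Theorem \ref{amenable}$(iv)$ gives $\rho=1$.

Now choose $\mu$ with $\|\mu s-\mu\|_1<\varepsilon/2$ for all $s\in S$. Since $\rho=1$, there is $w\in E$ with $\|w\|\le2$ and $\|w\mu\|=1$. The vector $v=w\mu$ satisfies $\|vs-v\|\le\|w\|\,\|\mu s-\mu\|_1<\varepsilon$.
\end{proof}

The trivial module need not embed in $E$, but Lemma \ref{almost} embeds it in $E_b/E_0$. This is the familiar ultrapower device; see \cite{BS} for its use in cohomology with unitary coefficients.

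\begin{prop}\label{residue}
Let $G$ be amenable and let $E$ satisfy Property \ref{hypo}. Then $\wgd R=\hd G\le\fd E+1$.
\end{prop}
\begin{proof}
We may assume that $d=\fd E$ is finite. By Lemma \ref{basic}$(ii)$, applied to $\C$ and to $E$, we may also assume that $G$ is countable. Put $Q=E_b/E_0$. Lemma \ref{sequences} and the exact sequence
\[
\Tor_{d+2}(E_b,-)\to\Tor_{d+2}(Q,-)\to\Tor_{d+1}(E_0,-)
\]
show that $\fd Q\le d+1$.

By Lemma \ref{almost}, there are unit vectors $v_j\in E$ with $\|v_jg-v_j\|\to0$ for every $g\in G$. The class $v$ of $(v_j)$ in $Q$ is non-zero and fixed by $G$. The quotient of the supremum norm makes $Q$ a Banach space on which $G$ acts by isometries. Choose a bounded functional $\lambda$ on $Q$ with $\lambda(v)=1$. For $q\in Q$, let $\lambda'(q)$ be the value of a fixed left invariant mean on the bounded function $g\mapsto\lambda(qg)$. Then $\lambda':Q\to\C$ is linear and $G$-invariant, and $\lambda'(v)=1$. Thus the trivial module $\C v$ is a direct summand of $Q$, and $\hd G\le d+1$.
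\end{proof}

The weak global dimension is now small enough for Lemma \ref{top} to apply.

\begin{prop}\label{product}
Let $G$ be countable and amenable, and let $E$ satisfy Property \ref{hypo}. Then $\fd R^{\N}\le\fd E$.
\end{prop}
\begin{proof}
Assume that $d=\fd E$ is finite. Proposition \ref{residue} gives $\wgd R\le d+1$, and Lemma \ref{sequences} gives $\fd E^{\N}\le d$. Since $R$ embeds in $E$, the module $R^{\N}$ embeds in $E^{\N}$. So $\fd R^{\N}\le d$ by Lemma \ref{top}.
\end{proof}

For the upper bound we need to approximate square-summable solutions of linear equations by finitely supported ones. The next lemma is known (see Elek \cite{E} and \cite[Theorem 6.37]{L}), and we recall the short proof.

\begin{lemma}\label{dense}
Let $G$ be amenable and let $A$ be an $m\times q$ matrix over $R$. Then $\{\varphi\in R^m\mid\varphi A=0\}$ is dense in $W=\{\xi\in\ell^2(G)^m\mid\xi A=0\}$.
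\end{lemma}
\begin{proof}
Let $U$ be a closed subspace of a finite power of $\ell^2(G)$ which is invariant under left translation, and let $P_U$ be the orthogonal projection onto it. The von Neumann dimension $\dim_GU$ is the trace of the compression of $P_U$ to the functions supported at $1$. By invariance, the compression of $P_U$ to the functions supported in a finite set $F$ has trace $|F|\dim_GU$. This compression is positive and fixes the elements of $U$ supported in $F$. So these elements form a space of dimension at most $|F|\dim_GU$.

Let $W_0\subset W$ be the closure of the finitely supported solutions, and let $V$ be the closure of $\ell^2(G)^mA$. Let $S$ be a finite set containing the supports of the entries of $A$. Multiplication by $A$ sends functions supported in $F$ to elements of $V$ supported in $FS$. Counting kernel and image, we get
\[
m|F|\le|F|\dim_GW_0+|FS|\dim_GV .
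\]
Theorem \ref{amenable}$(ii)$ yields $m\le\dim_GW_0+\dim_GV$. The von Neumann dimension is additive and faithful \cite[Theorem 1.12]{L}. Additivity gives $m=\dim_GW+\dim_GV$, and faithfulness then gives $W_0=W$.
\end{proof}

\begin{lemma}\label{limit}
Let $G$ be countable and amenable. Every finitely generated submodule $X$ of $\ell^2(G)$ is a direct limit of modules which embed in $R^{\N}$.
\end{lemma}
\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_m)$ be a row of generators of $X$. Then $X\cong R^m/K$, where $K$ is the right module of columns $c\in R^m$ with $\xi c=0$. For a finitely generated submodule $J\subset K$, let $J^{\perp}$ be the set of rows $\varphi\in R^m$ with $\varphi J=0$. Let $J'$ be the set of columns $c\in R^m$ with $J^{\perp}c=0$. Then $J'$ is a submodule containing $J$, and it increases with $J$.

Apply Lemma \ref{dense} to a matrix whose columns generate $J$. It shows that $\xi$ is a limit of elements of $J^{\perp}$. Hence $\xi c=0$ for every $c\in J'$, that is, $J'\subset K$. It follows that
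\[
X\cong\varinjlim_J R^m/J' .
\]
Finally, choose a sequence $(\varphi_j)$ which spans $J^\perp$ over $\C$. The map $c\mapsto(\varphi_jc)_j$ embeds $R^m/J'$ in $R^{\N}$.
\end{proof}

\begin{theorem}\label{formula}
Let $G$ be countable and amenable, and put $d=\max\{\hd G-1,\ \fd R^{\N}\}$.
\begin{itemize}
\item[(i)] Every Banach module with Property \ref{hypo} has flat dimension at least $d$.
\item[(ii)] Every submodule of $\ell^2(G)$, closed or not, has flat dimension at most $d$.
\end{itemize}
\end{theorem}
\begin{proof}
(i): This is the content of Propositions \ref{residue} and \ref{product}.

(ii): We may assume that $d$ is finite. Then $\wgd R\le d+1$ and $\fd R^{\N}\le d$. By Lemmas \ref{top} and \ref{limit}, every finitely generated submodule of $\ell^2(G)$ has flat dimension at most $d$. An arbitrary submodule is the direct limit of its finitely generated submodules.
\end{proof}

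\section{L\"uck's Conjecture}

We begin with the easy direction (compare \cite{M}), in a form that covers all our modules at once.

\begin{lemma}\label{easy}
If $G$ is locally virtually cyclic, then every submodule $X$ of $c_0(G)$ is flat. For an arbitrary $G$, such an $X$ is flat over the group algebra of each cyclic subgroup.
\end{lemma}
\begin{proof}
By Lemma \ref{basic}$(ii)$ and $(iii)$, the first assertion follows from the second. Finite groups have semisimple group algebras, so let $t\in G$ have infinite order. Over the principal ideal domain $\C[t,t^{-1}]$, torsion-free modules are flat. It therefore suffices to show that $t-z$ acts injectively on $c_0(G)$ for each non-zero $z\in\C$. If $ft=zf$, then $|f(xt^{-j})|=|z|^j|f(x)|$ for all $x\in G$ and $j\in\Z$. The left side tends to $0$ both as $j\to\infty$ and as $j\to-\infty$. Hence $f(x)=0$.
\end{proof}

The next lemma is the countable form of Chase's criterion for coherence \cite{C}.

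\begin{lemma}\label{chase}
If $G$ is countable and $R^{\N}$ is flat, then every finitely generated left ideal $I$ of $R$ is finitely presented.
\end{lemma}
\begin{proof}
Let $K$ be the kernel of a map $R^m\to R$ with image $I$, and let $(k_j)$ be a sequence which spans $K$ over $\C$. View $(k_j)$ as an element of $(R^m)^{\N}=R^{\N}\otimes R^m$. It maps to zero in $R^{\N}\otimes R$, so by flatness it comes from $R^{\N}\otimes K$. This means that there are $y_1,\dots,y_s\in K$ and $r_{ij}\in R$ with $k_j=\sum_{i=1}^s r_{ij}y_i$ for all $j$. Thus $y_1,\dots,y_s$ generate $K$.
\end{proof}

\begin{theorem}\label{hard}
If $G$ has a flat Banach module $E$ with Property \ref{hypo}, then $G$ is locally virtually cyclic.
\end{theorem}
\begin{proof}
The hypotheses pass to subgroups, so we may assume that $G$ is finitely generated. By Proposition \ref{nonamenable}, $G$ is amenable.

Let $I$ be the augmentation ideal of $R$, which is a finitely generated left ideal. Proposition \ref{residue} gives $\wgd R\le1$, so $I$ is flat. Proposition \ref{product} shows that $R^{\N}$ is flat, so $I$ is finitely presented by Lemma \ref{chase}. A finitely presented flat module is projective, and hence $\cd G\le1$. By Theorem \ref{dunwoody}, $G$ has a free subgroup of finite index. This subgroup is amenable, so it is cyclic.
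\end{proof}

The following example shows that the bound $\wgd R\le 1$ alone is not enough, and that Property \ref{hypo} cannot be replaced by the conclusion of Lemma \ref{almost}.

\begin{Example}\label{lamp}
Let $\Lambda=(\Z/2)\wr\Z$ be the lamplighter group, and let $B$ be the kernel of $\Lambda\to\Z$. The group $\Lambda$ is finitely generated and solvable, it is not virtually cyclic, and $\hd\Lambda=1$ by Theorem \ref{stammbach}. Let it act on $\ell^2(\Z)$ through $\Z$. This action is isometric and has almost invariant vectors. Since $B$ is locally finite, Lemma \ref{easy} gives
\[
H_i(\Lambda,\ell^2(\Z)\otimes_{\C}M)\cong H_i\bigl(\Z,\ell^2(\Z)\otimes_{\C}H_0(B,M)\bigr)=0
\]
for all $M$ and all $i\ge1$. So $\ell^2(\Z)$ is flat over $\C\Lambda$.
\end{Example}

The results can now be put together.

\begin{theorem}[Main Theorem]\label{main}
Let $E$ be one of $\vN(G)$, $C^*_r(G)$, $c_0(G)$ or $\ell^p(G)$ with $1\le p<\infty$.
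\begin{itemize}
\item[(i)] $E$ is flat if and only if $G$ is locally virtually cyclic.
\item[(ii)] If $G$ is amenable, then $\hd G-1\le \fd E\le \hd G$.
\item[(iii)] If $G$ is countable and amenable and $E\subset\ell^2(G)$, then $\fd E=\max\{\hd G-1,\ \fd R^{\N}\}$.
\end{itemize}
\end{theorem}
\begin{proof}
The module $E$ satisfies Property \ref{hypo} and is a submodule of $c_0(G)$. So $(i)$ follows from Lemma \ref{easy} and Theorem \ref{hard}. Part $(ii)$ follows from Proposition \ref{residue} and Lemma \ref{basic}$(i)$. Part $(iii)$ follows from Theorem \ref{formula}.
\end{proof}

Both values in $(ii)$ are attained whenever $\hd G$ is a positive integer, as the following families show.

\begin{cor}\label{values}
Let $E$ be as in Theorem \ref{main} and let $1\le n<\infty$. Each of the following groups has $\hd G=n$.
\begin{itemize}
\item[(i)] If $G$ is countable and amenable, $\hd G=\cd G=n$ and $E\subset\ell^2(G)$, then $\fd E=n-1$.
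\item[(ii)] If $G$ is torsion-free and solvable of Hirsch length $n$, then $\fd E=n-1$.
\item[(iii)] If $G=\Lambda^n$ is a direct power of the lamplighter group, then $\fd E=n$.
\end{itemize}
\end{cor}
\begin{proof}
In $(ii)$ and $(iii)$ we have $\hd G=n$ by Theorem \ref{stammbach}. In view of Theorem \ref{main}$(ii)$, it remains in each case to decide whether $\fd E\le n-1$.

(i): Every left module $M$ has a projective resolution $P$ of length $n$. The natural map $R^{\N}\otimes P_n\to P_n^{\N}$ is injective because $P_n$ is projective, and so is $P_n^{\N}\to P_{n-1}^{\N}$. Hence $R^{\N}\otimes P_n\to R^{\N}\otimes P_{n-1}$ is injective. This shows that $\fd R^{\N}\le n-1$, and Theorem \ref{main}$(iii)$ applies.

(ii): Let $A$ be a non-trivial abelian normal subgroup of $G$, of rank $a\ge1$, and put $Y=E\otimes_{\C}M$. The group $A$ is a directed union of subgroups $A'\cong\Z^a$. For $1\ne t\in A'$ we have
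\[
H_a(A',Y)\cong Y^{A'}\subset Y^{\langle t\rangle}\cong H_1(\langle t\rangle,Y)=0
\]
by Lemma \ref{easy}. So $H_q(A,Y)=0$ for all $q\ge a$. Since $\hd(G/A)=n-a$, the Lyndon--Hochschild--Serre spectral sequence gives $\Tor_n(E,M)\cong H_n(G,Y)=0$.

(iii): By Theorem \ref{main}$(i)$, there is a $\C\Lambda$-module $M$ with $\Tor_1^{\C\Lambda}(\ell^1(\Lambda),M)\ne0$. Let $X$ and $M'$ be the $n$-th algebraic tensor powers over $\C$ of $\ell^1(\Lambda)$ and $M$. The K\"unneth formula gives $\Tor_n(X,M')\ne0$. But $X\subset\ell^1(G)\subset E$ and $\wgd R=n$. Therefore Lemma \ref{top} excludes $\fd E\le n-1$.
\end{proof}

For $c_0(G)$ and for $\ell^p(G)$ with $p>2$, we have proved only the lower bound in the formula of Theorem \ref{main}$(iii)$, because Lemma \ref{dense} relies on Hilbert space geometry. This has no bearing on L\"uck's conjecture, but it leaves the following question.

\begin{Question}
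Is $\fd c_0(G)=\fd\vN(G)$ for every countable amenable group $G$?
\end{Question}

\end{document}
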